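\documentclass[11pt,letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.03in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}[2]{\langle #1,#2\rangle}

\title{L\^e's conjecture and the Reduction Theorem via reciprocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

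\begin{document}
\maketitle

\begin{abstract}
Let $\bn:(\C^2,0)\to(\C^3,0)$ be an injective holomorphic germ.
Portilla Cuadrado used knot Floer homology to prove that
$\ord_0(\bn)\leq4$. We give a short proof that $\ord_0(\bn)=1$, which
is L\^e's conjecture and contains that bound. Using the reciprocity law
for tame symbols, we compute the Euler characteristic of the Milnor
fiber of the image of $\bn$. If $(d\bn)_0=0$, the result is smaller
than Siersma's bound on the first Betti number allows.
\end{abstract}

\section{Introduction}

\subsection*{L\^e's conjecture and the Reduction Theorem}

By Mumford's theorem \cite{Mumford}, a singular surface germ whose link
is homeomorphic to $\mathbb S^3$ cannot be normal. Equisingular families
of singular plane branches give examples of such germs, and L\^e
conjectured that there are no others in $\C^3$. Passing to the
normalization turns this into an equivalent statement about maps
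\cite{Bobadilla}: an injective holomorphic germ
$\bn:(\C^2,0)\to(\C^3,0)$ has nonzero differential at the origin.

Write $\ord_0(\bn)$ for the least order of a component of $\bn$. The
Reduction Theorem of Portilla Cuadrado \cite[Theorem~1.1]{Portilla} says
that an injective germ with $(d\bn)_0=0$ has order $2$, $3$ or $4$.
Equivalently, every injective germ has order at most $4$. We prove it in
the following stronger form.

\begin{theorem}\label{thm:main}
If a holomorphic germ $\bn:(\C^2,0)\to(\C^3,0)$ has an injective
representative, then $\ord_0(\bn)=1$, that is, $(d\bn)_0\neq0$.
In particular, the Reduction Theorem holds.
\end{theorem}

\subsection*{Earlier approaches}

N\'emethi \cite{Nemethi} approached the conjecture by comparing a plane
section of the image with its preimage; see Keilen and Mond
\cite{KeilenMond} for a gap in that argument. Special cases were settled
by Luengo and Pichon \cite{LuengoPichon} (cyclic covers), Fern\'andez de
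Bobadilla \cite{Bobadilla} (images containing a smooth curve through the
origin) and Pe\~nafort Sanchis \cite{Penafort} (reflection maps). We
take the setting of plane sections from
\cite{Nemethi,Bobadilla,Portilla}. Identity \eqref{eq:milnor} below,
which we reprove, is \cite[equation~(4)]{Bobadilla}.

The proof in \cite{Portilla} constructs a cobordism from the connected
sum of the transverse knots of the image to a torus knot. It then
combines genus bounds from the $\Upsilon$ invariant with estimates from
polar curves and from a principalization. The same paper announces a
sequel excluding the orders $2$, $3$ and $4$ by different methods, found
with ChatGPT. We have not seen that sequel, so we cannot compare methods
with it, and we claim no priority for the statement of
Theorem~\ref{thm:main}.

Our topological input consists of two classical facts about Milnor
fibers of arbitrary hypersurfaces with one-dimensional singular locus:
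L\^e's attaching theorem \cite{Le} and Siersma's bound \cite{Siersma}.
The inequality that they give is the nonnegativity of Massey's beta
invariant \cite{Massey}, and Massey points out that his questions about
this invariant are related to L\^e's conjecture. The reciprocity law
that we use is also classical, and divided differences are a standard
tool for double points (see \cite{Mond}). Our contribution is formula
\eqref{eq:intro} and its proof.

\subsection*{Strategy and organization of the proof}

Let $X$ be the image of $\bn$ and $M$ its Milnor fiber. Let $\mu_i$ be
the transverse Milnor numbers along the branches of
$\operatorname{Sing}(X)$. In Section~\ref{sec:sections} we choose general
coordinates $(x,y)$ in the source and define integers $\kappa_i\geq1$ and
\[
 D=\dim_\C\ \C\{x,y,y'\}\Big/
 \Bigl(\frac{\bn(x,y)-\bn(x,y')}{y-y'}\Bigr),
\]
where the ideal is generated by the three components of the quotient.
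We will show that
\begin{equation}\label{eq:intro}
 \chi(M)=1-\sum_i\kappa_i\mu_i-D.
\end{equation}
Siersma's bound gives $\chi(M)\geq1-\sum_i\mu_i$. Hence $D=0$, which
means that $\partial\bn/\partial y$ does not vanish at the origin.

L\^e's theorem reduces \eqref{eq:intro} to the computation of one
intersection number. We compute it in Section~\ref{sec:reciprocity}, by
applying the reciprocity law on three surfaces and multiplying the
results. Section~\ref{sec:milnor} concludes the proof. The argument
treats all orders at once and uses no knot theory and no result of
\cite{Portilla}.

\subsection*{AI disclosure}

The proof and the text of this paper were produced by Claude, an AI
system.

\section{General coordinates and intersection numbers}
\label{sec:sections}

An injective germ $\bn$ is finite. Its image is therefore a surface germ
$X=\{F=0\}$, with $F$ reduced, and suitable representatives make $\bn$ a
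homeomorphism onto $X$. This map is the normalization of $X$, and it is
biholomorphic over the complement of $\Sigma=\operatorname{Sing}(X)$. If
$\Sigma\subset\{0\}$, the hypersurface $X$ is normal, so $\bn$ is an
embedding and Theorem~\ref{thm:main} holds. \textbf{From now on we
suppose that $\Sigma$ is a curve.}

Let $\Sigma_i$ be the branches of $\Sigma$, and let
$\Gamma_i=\bn^{-1}(\Sigma_i)$ be the corresponding reduced branches in
$\C^2$. Let $\mu_i$ be the Milnor number of a transverse plane section
of $X$ at a general point of $\Sigma_i$.

\begin{notation}
Let $C=\sum m_BB$ be a curve germ at a point $P$, whose branches $B$
have multiplicities $m_B$ and normalizations $\gamma_B$. We put
$i_P(C,f)=\sum m_B\ord(f\circ\gamma_B)$. If $C$ is a complete
intersection and $f$ is holomorphic, this is
$\dim_\C\mathcal O_{C,P}/(f)$. It is zero if $C$ is empty or $f$ is a
unit. In the plane we write $i_P(g,f)=i_P(\dv g,f)$. Coordinates used as
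subscripts denote partial derivatives.
\end{notation}

We use Teissier's lemma in the following form. If $g,\phi\in\C\{x,y\}$
vanish at the origin and are coprime, and $g$ is reduced, then
\begin{equation}\label{eq:teissier}
 i_0(g,\ g_x\phi_y-g_y\phi_x)=\mu(g)+i_0(g,\phi)-1.
\end{equation}
The case $\phi=x$ is \cite[Chapter~II, Proposition~1.2]{Teissier}. The
general case follows from it because, in general coordinates, the
Jacobian equals $-g_y\,d\phi/dx$ on each branch of $\{g=0\}$.

\subsection{General plane sections}

Choose general linear coordinates $(v,u,w)$ on $\C^3$. By Bertini's
theorem they satisfy:
\begin{itemize}
\item[(G1)] The germ $F(0,u,w)$ is reduced, and $F(0,0,w)\not\equiv0$.
\end{itemize}
We denote the pullbacks of the coordinates by the same letters, so that
$\bn=(v,u,w)$. Put
\[
 V_s=\{v=s\}\subset\C^2,\qquad W_s=X\cap\{v=s\},\qquad
 V=V_0,\qquad W=W_0.
\]
For linear coordinates $(x,y)$ on $\C^2$, put
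\[
 h=F_w\circ\bn,\qquad J=v_xu_y-v_yu_x.
\]
A different choice of $(x,y)$ only multiplies $J$ by a nonzero constant.
In the rest of the paper, $s$ is small and nonzero.

\begin{proposition}\label{prop:sections}
The functions $h$ and $J$ have the same zero set $R$, which is a curve
with $R\cap V=\{0\}$. The function $v$ has at most an isolated critical
point on $\C^2$, and $W_s$ is smooth outside $\Sigma$. Moreover,
\begin{align}
 \dv h&=\dv J+\sum_i\mu_i\Gamma_i,\label{eq:divisor}\\
 \mu(W)&=\mu(V)+\sum_i\mu_i\,i_0(\Gamma_i,v).\label{eq:milnor}
\end{align}
\end{proposition}

\begin{proof}
Recall that $\bn$ is a homeomorphism onto $X$, biholomorphic over the
smooth points. So each of the conditions $h(p)\neq0$ and $J(p)\neq0$
says that, near $\bn(p)$, the surface $X$ is the graph of a holomorphic
function of $(v,u)$. Thus $h$ and $J$ have the same zeros. By (G1),
$F_w$ does not vanish on $W\setminus\{0\}$, so $R\cap V=\{0\}$. The
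critical points of $v$ near the origin lie in $R\cap V$. Hence $V$ is
reduced, $V_s$ is smooth, and the curve $F(s,u,w)=0$ is smooth outside
the finite set $\Sigma\cap W_s$.

The curve $V_s$ meets every branch of $R$ transversely. Take
$q\in R\cap V_s$, put $Q=\bn(q)$, and let $k$ be the order of $u-u(q)$
on $V_s$ at $q$. On $V_s$, the function $J$ is a unit times the
derivative of $u$, so it has order $k-1$ at $q$. By injectivity,
$(W_s,Q)$ is a single branch, normalized by $(V_s,q)$. Applying
\eqref{eq:teissier} to this branch and to $u-u(q)$ shows that
$h|_{V_s}$ has order $\mu(W_s,Q)+k-1$ at $q$. The number $\mu(W_s,Q)$ is
$\mu_i$ if $q\in\Gamma_i$, and is zero if $Q\notin\Sigma$. This proves
\eqref{eq:divisor}.

The reduced curves $V$ and $W$ have the same normalization. Applying
\eqref{eq:teissier} to each of them, with $\phi=u$, gives
\[
 i_0(v,h)=\mu(W)+i_0(v,u)-1,\qquad i_0(v,J)=\mu(V)+i_0(v,u)-1.
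\]
Subtracting and using \eqref{eq:divisor}, we obtain \eqref{eq:milnor}.
\end{proof}

By (G1), the equations $F_u=F_w=0$ define a complete intersection curve
in $\C^3$ that meets $\{v=0\}$ only at the origin. The \emph{polar
curve} $\Pi$ consists of its branches not contained in $\Sigma$, with
their multiplicities. Since $W_s$ is smooth outside $\Sigma$, no branch
of $\Pi$ lies in $X$.

\subsection{Pairs of points and divided differences}

On $\C^2\times\C^2$, a prime indicates a function of the second factor.
The map $(v,u):(\C^2,0)\to(\C^2,0)$ is finite by (G1), so the set
$\{v=v',\ u=u'\}$ has pure dimension two. Let $Y$ be the reduced union
of its components other than the diagonal. Since $(v,u)$ is locally
injective outside $R$, the surface $Y$ meets the diagonal only at points
$(q,q)$ with $q\in R$. The injectivity of $\bn$ gives
\begin{equation}\label{eq:injective}
 w\neq w'\quad\text{at every point of $Y$ off the diagonal.}
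\end{equation}

\begin{lemma}\label{lem:general}
General linear coordinates $(x,y)$ on $\C^2$ satisfy:
\begin{itemize}
\item[\textup{(G2)}] $i_0(B,v_y)<i_0(B,v)$ for every branch $B$ of $R$.
\item[\textup{(G3)}] $Y\cap\{v=0\}\cap\{x=x'\}=\{0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Along a branch $B$ of $R$ we can write
$(dv)_{\gamma_B(\tau)}=\tau^r\ell+O(\tau^{r+1})$, where $\ell$ is a
nonzero linear form on $\C^2$. The chain rule gives $i_0(B,v)\geq r+1$.
If $x$ is not proportional to $\ell$, then $i_0(B,v_y)=r$.

Since $R\cap V=\{0\}$, no branch of the curve $Y\cap\{v=0\}$ lies in the
diagonal. For each branch there is therefore at most one linear form
$x$, up to scale, such that $x-x'$ vanishes on it. So the two conditions
exclude only finitely many forms $x$ up to scale.
\end{proof}

Fix such coordinates. Each $\Gamma_i$ is a branch of $R$, so (G2) gives
\begin{equation}\label{eq:kappa}
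 \kappa_i:=i_0(\Gamma_i,v)-i_0(\Gamma_i,v_y)\geq1.
\end{equation}
For $g\in\C\{x,y\}$, put $\Delta g=(g(x,y)-g(x,y'))/(y-y')$. This is a
holomorphic function on $\{x=x'\}\cong\C^3$, and it restricts to $g_y$
on $\{y=y'\}$. Define
\[
 Z=\{\Delta v=\Delta u=0\},\qquad
 D=\dim_\C\C\{x,y,y'\}/(\Delta v,\Delta u,\Delta w).
\]
The intersection $Z\cap\{y=y'\}$ is $\{v_y=u_y=0\}$. It lies in
$R\cap\{v_y=0\}$, so by (G2) it contains no point other than the origin.
Thus $Z$ is a complete intersection curve, possibly empty, and we give
its branches their multiplicities. The set $Z\setminus\{0\}$ consists
exactly of the points of $Y\cap\{x=x'\}$ off the diagonal. By (G3) and
\eqref{eq:injective}, neither $v$ nor $w-w'$ vanishes there. Since
$w-w'=(y-y')\Delta w$ on $Z$, the number $D$ is finite and
\begin{equation}\label{eq:Z}
 i_0(Z,w-w')=i_0(v_y,u_y)+D.
\end{equation}

\section{Reciprocity}
\label{sec:reciprocity}

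In this section we compute $i_0(\Pi,F)$. We write $A\asymp B$ if $A/B$
stays between two positive constants as $s\to0$. For a germ $T$ on which
$v$ is defined, $T_s$ denotes the slice $\{v=s\}$ of a small
representative.

Intersection numbers can be read from these slices. Let $C$ be a curve
germ with multiplicities and $f$ a meromorphic function on it. If
neither $v$ nor $f$ vanishes identically on a branch, then
\begin{equation}\label{eq:norm}
 \prod_{P\in C_s}|f(P)|^{\,i_P(C,v-s)}\asymp|s|^{\,i_0(C,f)}.
\end{equation}
Indeed, a branch parametrized so that $v=\tau^e$ has $e$ points in the
slice, each with $|\tau|=|s|^{1/e}$.

\subsection{Tame symbols on a surface germ}

\begin{definition}
On a curve branch with normalizing parameter $t$, let
$f=f_0t^m+\cdots$ and $g=g_0t^l+\cdots$, with $f_0g_0\neq0$. Their
\emph{symbol} is
\[
 \sym fg=\bigl|(f^l/g^m)(0)\bigr|=|f_0|^l/|g_0|^m.
\]
For a point $P$ of a curve $C$, we let $\sym fg_{C,P}$ be the product of
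the symbols on the branches of $C$ at $P$, repeated according to their
multiplicities.
\end{definition}

This is the absolute value of the tame symbol, and it does not depend on
$t$. Note that
\begin{equation}\label{eq:unit}
 \sym fg_{C,P}=|f(P)|^{\,i_P(C,g)}\qquad\text{if $f$ is a unit at $P$.}
\end{equation}
The next lemma is a form of the classical reciprocity law for tame
symbols on a two-dimensional local ring (see \cite{Stacks}). We include
a proof.

\begin{lemma}\label{lem:reciprocity}
Let $(T,0)$ be an analytic germ of pure dimension two. Its components
may carry multiplicities, which their slices inherit. Let $v,f,g$ be
holomorphic functions on $T$ that vanish at $0$ and satisfy
$\{v=fg=0\}=\{0\}$. Then
\[
 \prod_{P\in T_s}\sym fg_{T_s,P}\asymp1.
\]
\end{lemma}

\begin{proof}
Only the finitely many zeros of $fg$ on $T_s$ contribute. The product is
multiplicative in $T$, so we may assume that $T$ is reduced and
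irreducible. Normalize $T$ and then modify it over the origin, to obtain
a smooth surface $\widetilde T$ on which $\{fg=0\}=\bigcup_jC_j$ has
simple normal crossings. Each $C_j$ is either a compact curve over the
origin, or a disk whose center lies over the origin and on which $v$ is
nonconstant. All the crossings lie over the origin.

Let $m_j$ and $l_j$ be the orders of $f$ and $g$ along $C_j$. Then
$\phi_j=(f^{l_j}/g^{m_j})|_{C_j}$ is a nonzero meromorphic function on
$C_j$, whose zeros and poles lie at the crossings. At a point of
$C_j\cap C_k$ its order is $m_kl_j-m_jl_k$, which is antisymmetric in
$j$ and $k$. So the orders of all the $\phi_j$ add up to zero. Each
compact $C_j$ contributes zero to this sum. Hence the orders of the
$\phi_j$ at the centers of the disks also add up to zero.

The slice $\widetilde T_s$ is smooth and is the normalization of $T_s$.
It misses the compact curves and meets the disks transversely. At a
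point $P\in\widetilde T_s\cap C_j$ the symbol is $|\phi_j(P)|$. The
lemma follows by applying \eqref{eq:norm} to $\phi_j$ on each disk.
\end{proof}

\subsection{The three symbols at a ramification point}

Let $S$ be the divisor of $F_w$ in $\C^3$. Its slice $S_s$ is the
divisor of $F_w(s,u,w)$ in the $(u,w)$-plane. We will apply
Lemma~\ref{lem:reciprocity} to
\[
 (h,J)\ \text{ on }\C^2,\qquad
 (w-w',\,x-x')\ \text{ on }Y,\qquad
 (F,F_u)\ \text{ on }S.
\]
Its hypothesis holds on $\C^2$ because $R\cap V=\{0\}$. It holds on $Y$
by the same fact together with \eqref{eq:injective} and (G3), and on $S$
by (G1). Each point $q\in R_s$ contributes one factor to each of the
three products, namely
\[
 A_q=\sym hJ_{V_s,q},\qquad
 B_q=\sym{w-w'}{x-x'}_{Y_s,(q,q)},\qquad
 C_q=\sym F{F_u}_{S_s,\bn(q)}.
\]

\begin{proposition}\label{prop:local}
Let $N_q$ be the order of $h|_{V_s}$ at $q\in R_s$. Then, uniformly in
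$q$,
\[
 A_qB_qC_q\asymp|v_y(q)|^{-N_q}.
\]
\end{proposition}

\begin{proof}
We express the three symbols in terms of three nonzero coefficients
$a,b,c$, which will cancel in the product.

By (G2), $v_y(q)\neq0$, so $t=x-x(q)$ is a coordinate on $V_s$ at $q$.
Put $Q=\bn(q)$ and $z=u-u(q)$, and write
\[
 z=at^k+\cdots\quad\text{on }V_s,\qquad a\neq0.
\]
Here $k\geq2$ because $J(q)=0$. Since $z$ is the $k$th power of a local
coordinate, the solutions $t'$ of $z(t')=z(t)$ are holomorphic functions
$t_\zeta=\zeta t+\cdots$, indexed by the $k$th roots of unity. By
injectivity,
\begin{equation}\label{eq:b}
 \prod_{\zeta\neq1}\bigl(w(t)-w(t_\zeta)\bigr)=bt^N+\cdots
\end{equation}
for some $N$ and some $b\neq0$.

Regard $F$ as a function of $(z,w)$ on the plane $\{v=s\}$. The germ
$(W_s,Q)$ is the single branch parametrized by $t$, so it meets
$\{z=0\}$ with multiplicity $k$. Weierstrass preparation at $Q$ gives
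\begin{equation}\label{eq:weierstrass}
 F=U\prod_{i=1}^{k}\bigl(w-w_i(z)\bigr),\qquad
 F_w=\widehat U\prod_{j=1}^{k-1}\bigl(w-\omega_j(z)\bigr),
\end{equation}
where $U$ and $\widehat U$ are units and the roots are listed with
multiplicity. Put $c=U(Q)$. Setting $z=0$ shows that
$\widehat U(Q)=kc$. For $z=z(t)$, the roots $w_i$ are the numbers
$w(t_\zeta)$. Therefore, on $V_s$,
\begin{equation}\label{eq:hJ}
 h=cb\,t^N+\cdots,\qquad
 J=-v_y\frac{dz}{dt}=-ka\,v_y(q)\,t^{k-1}+\cdots.
\end{equation}
In particular $N=N_q$. By \eqref{eq:divisor} we have
$k-1\leq N\leq i_0(v,h)$, so $k$ and $N$ are bounded independently of
$s$ and $q$.

\smallskip
\noindent\emph{The symbol on $V_s$.} From \eqref{eq:hJ} we read
\begin{equation}\label{eq:A}
 A_q\asymp\frac{|cb|^{k-1}}{|a\,v_y(q)|^N}.
\end{equation}

\noindent\emph{The symbol on $Y_s$.} The branches of $Y_s$ at $(q,q)$
are $t\mapsto(t,t_\zeta)$ for $\zeta\neq1$. On such a branch,
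$x-x'=(1-\zeta)t+\cdots$ has order one. Writing
$w-w'=b_\zeta t^{N_\zeta}+\cdots$ with $b_\zeta\neq0$, we find that the
symbol is $|b_\zeta|/|1-\zeta|^{N_\zeta}$. By \eqref{eq:b},
$\prod b_\zeta=b$ and $\sum N_\zeta=N$. Hence
\begin{equation}\label{eq:B}
 B_q\asymp|b|.
\end{equation}

\noindent\emph{The symbol on $S_s$.} Parametrize a branch of $S_s$ at
$Q$ so that $z=\tau^l$, and write $F=\alpha\tau^e+\cdots$ on it, with
$\alpha\neq0$. Here $1\leq l\leq k-1$ and $1\leq e\leq i_Q(F,F_w)=N$.
Since $F_w$ vanishes on the branch, we have
\[
 F_u=\frac{dF}{dz}=\frac el\,\alpha\,\tau^{e-l}+\cdots
\]
there, and the symbol is $(l/e)^e|\alpha|^{-l}$. The branch accounts for
$l$ of the roots $\omega_j(z)$, and the product of $F(z,\omega_j(z))$
over these roots is $\pm\alpha^lz^e+\cdots$. Multiplying over the
branches, with their multiplicities, we get $C_q\asymp|\lambda|^{-1}$,
where $\lambda$ is the leading coefficient of
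$\prod_jF(z,\omega_j(z))$.

To find $\lambda$, compute $\prod_{i,j}(w_i-\omega_j)$ from each of the
factorizations \eqref{eq:weierstrass}:
\[
 \prod_{j=1}^{k-1}\frac{F(z,\omega_j)}{U(z,\omega_j)}
 =\pm\prod_{i=1}^{k}\frac{F_w(z,w_i)}{\widehat U(z,w_i)}.
\]
As $z\to0$, the products of the denominators tend to $c^{k-1}$ and
$(kc)^k$, respectively. By \eqref{eq:hJ}, the product of the numerators
on the right is
\[
 \prod_\zeta h(t_\zeta)=\pm(cb)^kt^{kN}+\cdots
 =\pm(cb)^k(z/a)^N+\cdots.
\]
Thus $\lambda=\pm k^{-k}c^{k-1}b^ka^{-N}$, and
\begin{equation}\label{eq:C}
 C_q\asymp\frac{|a|^N}{|c|^{k-1}|b|^k}.
\end{equation}
Multiplying \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:C} proves the
proposition.
\end{proof}

\begin{corollary}\label{cor:global}
We have $i_0(\Pi,F)+i_0(Z,w-w')=i_0(h,v_y)$.
\end{corollary}

\begin{proof}
The zeros of $hJ$ on $V_s$ are the points of $R_s$, so
Lemma~\ref{lem:reciprocity} gives
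\[
 \prod_{q\in R_s}A_q\asymp1.
\]

By \eqref{eq:injective}, the zeros of $(w-w')(x-x')$ on $Y_s$ are the
points $(q,q)$ with $q\in R_s$ and the points $P\in Z_s$. Near such a
point $P$, the curve $Y_s$ is the divisor of $u-u'$ in $V_s\times V_s$.
This divisor is reduced because $u|_{V_s}$ has isolated critical points.
As $y-y'$ is a unit at $P$,
\[
 i_P(Y_s,x-x')
 =\dim_\C\mathcal O_{\C^4,P}/(v-s,\,v-v',\,u-u',\,x-x')
 =i_P(Z,v-s).
\]
The function $w-w'$ is also a unit at $P$. By \eqref{eq:unit} and
\eqref{eq:norm}, the product of the symbols over $Z_s$ is
$\asymp|s|^{i_0(Z,w-w')}$. So Lemma~\ref{lem:reciprocity} gives
\[
 \prod_{q\in R_s}B_q\asymp|s|^{-i_0(Z,w-w')}.
\]

The zeros of $F$ on $S_s$ are the points $\bn(q)$ with $q\in R_s$. The
other zeros of $FF_u$ are the points $P\in\Pi_s$, and there
$i_P(S_s,F_u)=i_P(\Pi,v-s)$. In the same way we obtain
\[
 \prod_{q\in R_s}C_q\asymp|s|^{-i_0(\Pi,F)}.
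\]

On the other hand, Proposition~\ref{prop:local} and \eqref{eq:norm},
applied to $v_y$ on $\dv h$, give
\[
 \prod_{q\in R_s}A_qB_qC_q\asymp\prod_{q\in R_s}|v_y(q)|^{-N_q}
 \asymp|s|^{-i_0(h,v_y)}.
\]
Comparing the exponents of $|s|$ finishes the proof.
\end{proof}

\begin{remark}
As an illustration, take the map $(v,u,w)=(x^3+y^2,\,y,\,x^2)$ of
\cite{KeilenMond}, with the source variables exchanged so that
(G1)--(G3) hold. Here $F=w^3-(v-u^2)^2$, $h=3x^4$ and $v_y=2y$. The
curve $Z$ is empty and $\Pi$ is twice the $v$-axis. Both sides of
Corollary~\ref{cor:global} equal $4$.
\end{remark}

\section{The Milnor fiber and proof of the main theorem}
\label{sec:milnor}

\subsection{The Euler characteristic of the Milnor fiber}

We recall two classical results. Neither involves a parametrization of
the surface. Both are also stated in \cite[Section~3]{LeMassey}.

\begin{theorem}\label{thm:classical}
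Let $F:(\C^3,0)\to(\C,0)$ be a holomorphic germ with one-dimensional
critical locus, and let $M$ be its Milnor fiber.
\begin{enumerate}
\item[\textup{(i)}] \textup{(L\^e \cite{Le}.)} Let $v$ be a general
linear form and $\Pi$ the associated polar curve. Up to homotopy, $M$ is
obtained from the Milnor fiber of $F|_{\{v=0\}}$ by attaching
$i_0(\Pi,F)$ cells of dimension two.
\item[\textup{(ii)}] \textup{(Siersma \cite{Siersma}.)} We have
$b_1(M)\leq\sum_i\mu_i$, where the sum contains one transverse Milnor
number for each branch of the critical locus.
\end{enumerate}
\end{theorem}

Part~(ii) reflects the perversity of the vanishing cycles of $F$. Their
lowest cohomology sheaf has no nonzero section supported at the origin,
so its stalk $H^1(M)$ injects into the sum of its stalks at one general
point of each branch. See also \cite[Theorem~5.1]{Massey}.

\begin{proposition}\label{prop:euler}
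The Milnor fiber $M$ of the image of $\bn$ satisfies
\[
 \chi(M)=1-\sum_i\kappa_i\mu_i-D.
\]
\end{proposition}

\begin{proof}
Since $J\equiv v_xu_y$ modulo $v_y$, we have
$i_0(J,v_y)=\mu(V)+i_0(v_y,u_y)$. So \eqref{eq:divisor} gives
\[
 i_0(h,v_y)=\mu(V)+i_0(v_y,u_y)+\sum_i\mu_i\,i_0(\Gamma_i,v_y).
\]
Substituting this and \eqref{eq:Z} into Corollary~\ref{cor:global}, we
get
\[
 i_0(\Pi,F)=\mu(V)+\sum_i\mu_i\,i_0(\Gamma_i,v_y)-D.
\]
By Theorem~\ref{thm:classical}(i) and \eqref{eq:milnor},
\[
 \chi(M)=1-\mu(W)+i_0(\Pi,F)
 =1-\sum_i\mu_i\bigl(i_0(\Gamma_i,v)-i_0(\Gamma_i,v_y)\bigr)-D.
\]
The differences in parentheses are the numbers $\kappa_i$ of
\eqref{eq:kappa}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As explained at the start of Section~\ref{sec:sections}, we may assume
that $\Sigma$ is a curve. By Theorem~\ref{thm:classical}, $M$ has the
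homotopy type of a connected complex of dimension at most two, and
\[
 \chi(M)=1-b_1(M)+b_2(M)\geq1-\sum_i\mu_i.
\]
Comparing with Proposition~\ref{prop:euler}, we obtain
\[
 D+\sum_i(\kappa_i-1)\mu_i\leq0.
\]
Every $\kappa_i$ is at least $1$ by \eqref{eq:kappa}, so $D=0$.
Therefore one of $\Delta v$, $\Delta u$, $\Delta w$ is a unit. Their
values at the origin are $v_y(0)$, $u_y(0)$, $w_y(0)$. Hence
$(d\bn)_0\neq0$ and $\ord_0(\bn)=1$. In particular, no injective germ
has order $5$ or more, which is the Reduction Theorem.
\end{proof}

\end{document}
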